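\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\arc}[2]{\mathopen]#1,#2\mathclose[}
\newcommand{\one}{\mathbf{1}}

\subjclass[2020]{53C24, 53C65, 53C23, 35R30}
\title{Boundary rigidity for continuous Riemannian metrics on the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Boundary rigidity, Travel time tomography, Continuous metrics, Santal\'o formula}

\begin{document}

\begin{abstract}
We prove that a continuous Riemannian metric on the disc with nonpositive curvature in the sense of Alexandrov is determined by its boundary distances among all continuous Riemannian metrics. We also prove that a continuous conformal factor is determined, with a sharp stability estimate, whenever the boundary distance function is $C^1$ off the diagonal. Both results follow from a Santal\'o formula which does not require a geodesic flow.
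\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity needed to recover a metric from the distances between boundary points. Let $D \subset \mathbb{R}^2$ be the closed unit disc, and identify $\partial D$ with $\T = \mathbb{R}/2\pi\mathbb{Z}$. A continuous Riemannian metric $g$ on $D$ defines a distance $d_g$, the infimum of lengths of Lipschitz curves in $D$. We write $\tau_g$ for the restriction of $d_g$ to $\T \times \T$. The boundary rigidity problem (see \cite{Cro91,Mic,PU}) asks for which $g_0$
\begin{equation}\label{eq:brp}\tag{BRP}
\tau_g = \tau_{g_0} \quad \Longrightarrow \quad \text{there is an isometry } (D,d_g) \to (D,d_{g_0}) \text{ fixing } \partial D \text{ pointwise}.
\end{equation}
Its conformal version is the inverse kinematic problem (see \cite{Muk}), which asks when
\begin{equation}\label{eq:ikp}\tag{IKP}
\tau_{\rho_1^2 g} = \tau_{\rho_2^2 g} \quad \Longrightarrow \quad \rho_1 = \rho_2 .
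\end{equation}
For Euclidean $g$, this is the recovery of the wave speed $1/\rho$ from first arrival times.

For smooth metrics, both problems have classical answers. A smooth metric is called simple if the boundary is strictly convex and any two points are joined by a unique geodesic, which depends smoothly on them. Mukhometov \cite{Muk} proved \eqref{eq:ikp} for simple metrics, together with a stability estimate; a proof of uniqueness based on Santal\'o's formula is given in \cite{Cro91}. Michel \cite{Mic} conjectured \eqref{eq:brp} for simple metrics. This was proved in negative and nonpositive curvature by Otal \cite{Ota} and Croke \cite{Cro90} (see also \cite{CFF}), and for all simple surfaces by Pestov and Uhlmann \cite{PU}.

Physical media are not smooth, and several recent works ask how much of this theory survives in low regularity. Lam \cite{Lam} carried out the main step of \cite{PU} for simple metrics of class $C^{17}$. Ilmavirta and Kykk\"anen \cite{IK} solved the linearisation of \eqref{eq:ikp} for simple metrics of class $C^{1,1}$; see also \cite{KMS}. All these proofs use the geodesic flow, and for this reason $C^{1,1}$ is a barrier. Below it geodesics may branch (see \cite{Har}), and for a continuous metric there is no geodesic equation at all. The problems \eqref{eq:brp} and \eqref{eq:ikp}, however, involve no derivatives of the metric. As far as we know, it has remained open whether a continuous medium can imitate the travel times of a smooth simple one, either within a conformal class or when the smooth metric has variable nonpositive curvature.

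We settle both cases, and the reference metric may itself be merely continuous. Our main result, Theorem \ref{thm:rigidity}, states that \eqref{eq:brp} holds for all continuous $g$ whenever $g_0$ is continuous and $(D,d_{g_0})$ is a $\mathrm{CAT}(0)$ space. Nothing is assumed about the curvature or the geodesics of $g$, or about convexity of the boundary.

The conformal problem needs no curvature bound. We only impose the following condition on the data:
\begin{equation}\label{eq:H}\tag{H}
\text{for a.e. } s \in \T, \text{ the derivative } \partial_s \tau(s,t) \text{ exists for all } t \neq s \text{ and is continuous in } t.
\end{equation}
It holds if $\tau$ is $C^1$ off the diagonal, and in particular for the data of any simple metric. Theorem \ref{thm:stability} shows that under \eqref{eq:H} the implication \eqref{eq:ikp} holds among all continuous conformal factors, and that Mukhometov's estimate holds with its sharp constant. Uniqueness fails if \eqref{eq:H} is dropped, and also if continuity is weakened to upper semicontinuity.

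Both results rest on Theorem \ref{thm:santalo}. It says that under \eqref{eq:H} the shortest paths between boundary points, weighted by the measure $\partial_s \partial_t \tau$, are equidistributed in the unit tangent bundle. The difficulty is that these paths could a priori branch, go around a region and merge again, leaving no trace in the data. To exclude this, we view $\partial_s\partial_t\tau$ as a boundary-to-boundary transport plan and identify its flow with rotated gradients of differences of distance functions. This is an instance of the planar correspondence between least gradient functions and optimal transport, for which see \cite{DS,GRS} and, for the role of the Kantorovich potential, \cite{Gor}. We compare the mass of this flow with Ivanov's formula for the area \cite{Iva}, which goes back to \cite{BI,CK}. The proof of Theorem \ref{thm:rigidity} then uses Otal's idea of averaging angles \cite{Ota}.

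Section \ref{sec:preliminaries} collects the facts valid for every continuous metric. In Section \ref{sec:formulas} we prove the Crofton and Santal\'o formulas under \eqref{eq:H}. Section \ref{sec:rigidity} is devoted to \eqref{eq:brp} and Section \ref{sec:stability} to \eqref{eq:ikp}.

\section{Preliminaries}\label{sec:preliminaries}

Throughout this Section, $g$ is an arbitrary continuous Riemannian metric on $D$, and we write $d = d_g$ and $\tau = \tau_g$. The gradient, the scalar product, the area measure $A$ and the rotation $J$ by $\frac{\pi}{2}$ are those of $g$. We set $v \times w = \langle Jv, w \rangle$, so that $\mathrm{d}u_1 \wedge \mathrm{d}u_2 = \nabla u_1 \times \nabla u_2 \dd A$. The open and closed counterclockwise arcs from $s$ to $t$ are denoted by $\arc{s}{t}$ and $[s,t]$. We let $\ell(s)$ be the $g$-speed of the parametrisation $s \mapsto e^{is}$, and $L = \int_\T \ell$. Finally,
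\begin{equation*}
f_s(x) = d(s,x) \qquad \text{for } s \in \T, \ x \in D.
\end{equation*}

The distance $d$ is bi-Lipschitz equivalent to the Euclidean one, and any two points are joined by a shortest path, which we parametrise by arc length. Since $g$ is continuous and $D$ is convex, for every $x \in D$
\begin{equation}\label{eq:blowup}
d(y,z) = (1+o(1))\, |y-z|_{g(x)} \qquad \text{as } y,z \to x.
\end{equation}
In particular, a shortest path has unit velocity wherever it is differentiable. Likewise $|\nabla f_s| = 1$ at every interior point of differentiability, because $f_s$ is $1$-Lipschitz and decreases at unit rate along a shortest path to $s$.

We will often use the \emph{crossing principle}: if $s_1,s_2,s_3,s_4 \in \T$ are in cyclic order, then every path in $D$ from $s_1$ to $s_3$ meets every path in $D$ from $s_2$ to $s_4$. Together with the triangle inequality, it shows that for disjoint arcs $[s,s']$ and $[t,t']$
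\begin{equation}\label{eq:defmu}
\mu([s,s'] \times [t,t']) := \tau(s,t) + \tau(s',t') - \tau(s,t') - \tau(s',t) \geq 0.
\end{equation}
Thus $\mu = \partial_s\partial_t \tau$ is a positive measure on $G = \{ (s,t) \in \T^2 : s \neq t \}$. It gives no mass to horizontal or vertical lines, since $\tau$ is continuous. Letting the two arcs fill the circle, we get the first of the identities
\begin{equation}\label{eq:mass}
\mu\big(\arc{s}{t} \times \arc{t}{s}\big) = 2\tau(s,t), \qquad \mu(G) = 2L.
\end{equation}
The second follows by summing the first over finer and finer partitions of $\T$ and using \eqref{eq:blowup}.

For a given $n$, consider the points $s_i = 2\pi i/2^n$, with $i$ taken modulo $2^n$, and set
\begin{equation*}
I_i = [s_i,s_{i+1}], \qquad f_i = f_{s_i}, \qquad h_i = f_{i+1} - f_i.
\end{equation*}
We suppress $n$ from the notation. Let $Q$ be the set of all these points for all $n$. Let $D'$ be the set of interior points at which every $f_s$ with $s \in Q$ is differentiable; it has full measure. The next two statements are versions of arguments from \cite{Iva}. We give proofs which do not use directions of geodesics.

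\begin{lemma}\label{lem:perimeter}
At every $x \in D'$ we have $\sum_i |\nabla h_i| \leq 2\pi$.
\end{lemma}

\begin{proof}
Let $y \in D$, let $u(s) = f_s(y) - f_s(x)$, and let $t_1,\dots,t_4$ be in cyclic order. Join $y$ to $t_1$ and $t_3$, and join $x$ to $t_2$ and $t_4$, by shortest paths. By the crossing principle, for some odd $j$ and even $k$ the path from $y$ to $t_j$ meets the path from $x$ to $t_k$. Exchanging their ends gives $f_{t_j}(y) + f_{t_k}(x) \geq f_{t_k}(y) + f_{t_j}(x)$. Hence
\begin{equation*}
\max(u(t_1),u(t_3)) \geq \min(u(t_2),u(t_4)).
\end{equation*}
Take $y = x + \varepsilon v$ with $|v| = 1$ and let $\varepsilon \to 0$. The same inequality then holds for $u(s) = \langle \nabla f_s(x), v \rangle$, $s \in Q$. So the cyclic sequence $\langle \nabla f_i, v \rangle \in [-1,1]$ crosses almost every level at most twice, and $\sum_i |\langle \nabla h_i, v\rangle| \leq 4$. It remains to average over $v$, since the mean of $|\langle w,v \rangle|$ is $\frac{2}{\pi}|w|$.
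\end{proof}

\begin{proposition}\label{prop:stokes}
Let $g_1, g_2$ be continuous metrics on $D$, and mark the objects attached to them by the indices $1$ and $2$. Then
\begin{equation*}
\int_G \tau_1 \dd\mu_2 = \lim_{n \to \infty} \sum_i \int_D \mathrm{d}f^1_i \wedge \mathrm{d}h^2_i .
\end{equation*}
\end{proposition}

\begin{proof}
By the Stokes formula for Lipschitz functions, the $i$-th term equals $\int_\T \tau_1(s_i,t) \dd h^2_i(t)$. The part of this integral over $I_i$ is $O(4^{-n})$. On $\T \setminus I_i$ we have $\mathrm{d}h^2_i(t) = \mu_2(I_i \times \mathrm{d}t)$ by \eqref{eq:defmu}. We sum over $i$ and use dominated convergence.
\end{proof}

\section{Integral formulas}\label{sec:formulas}

In this Section, $g$ is a continuous metric whose boundary distance function satisfies \eqref{eq:H}. For each $\xi = (s,t) \in G$ we choose a shortest path $\gamma_\xi : [0,\tau(\xi)] \to D$ from $s$ to $t$. By compactness of the set of shortest paths, the choice can be made Borel in $\xi$. These paths may touch the boundary and may overlap.

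We first define the left side of $\gamma_\xi$. Continue $\gamma_\xi$ radially from $e^{it}$ to $2e^{it}$, then counterclockwise along the circle of radius $2$ to $2e^{is}$, and then radially to $e^{is}$. This is a positively oriented Jordan curve. Its interior $\Omega_\xi$ contains the open sector of the annulus $\{1<|x|<2\}$ over $\arc{t}{s}$, and is disjoint from the sector over $\arc{s}{t}$. Consequently, for paths in $D$,
\begin{equation}\label{eq:separation}
\text{every path from } D \cap \Omega_\xi \text{ to } \arc{s}{t}, \text{ and every path from } D \setminus \Omega_\xi \text{ to } \arc{t}{s}, \text{ meets } \gamma_\xi.
\end{equation}
Moreover, Green's formula gives for every smooth $1$-form $\eta$
\begin{equation}\label{eq:green}
\int_{D \cap \Omega_\xi} \mathrm{d}\eta = \int_{\gamma_\xi} \eta + \int_{\arc{t}{s}} \eta.
\end{equation}

The following Crofton formula is the only place in this Section where \eqref{eq:H} is used directly.

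\begin{proposition}\label{prop:crofton}
For every arc $I = [\sigma,\sigma']$ and every $x \in D$,
\begin{equation}\label{eq:crofton}
f_{\sigma'}(x) - f_\sigma(x) = \mu(\{ \xi = (s,t) : \ s \in I, \ x \in \Omega_\xi \}) - \int_I \ell .
\end{equation}
Moreover, for every bounded Borel vector field $Y$ vanishing on $\partial D$,
\begin{equation}\label{eq:flow}
\int_{\{s \in I\}} \int_0^{\tau(\xi)} \langle Y, \dot\gamma_\xi \rangle \dd r \dd\mu(\xi) = \int_D \langle Y, -J \nabla (f_{\sigma'} - f_\sigma) \rangle \dd A.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:H} and \eqref{eq:defmu}, for a.e. $s$ the function $a_s(t) = \partial_s \tau(s,t)$ is continuous and nondecreasing for $s < t < s+2\pi$, and $\mu = \mathrm{d}a_s(t) \dd s$. We have $|a_s| \leq \ell(s)$ and $\mu(G) = 2L$. Hence, for a.e. $s$, the function $a_s$ increases from $-\ell(s)$ to $\ell(s)$.

Fix $x$, and fix such an $s$ at which $w = \partial_s f_s(x)$ exists. Note that $|w| \leq \ell(s)$. Let $\xi = (s,t)$. If a shortest path from $s'$ to $x$ meets $\gamma_\xi$, then exchanging the ends gives
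\begin{equation*}
f_{s'}(x) - f_s(x) \geq \tau(s',t) - \tau(s,t).
\end{equation*}
If $x \in \Omega_\xi$, by \eqref{eq:separation} this applies as $s' \downarrow s$, and so $w \geq a_s(t)$. If $x \notin \Omega_\xi$, it applies as $s' \uparrow s$, and so $w \leq a_s(t)$. Therefore
\begin{equation*}
\{ t : a_s(t) < w \} \subset \{ t : x \in \Omega_{(s,t)} \} \subset \{ t : a_s(t) \leq w \}.
\end{equation*}
Since $a_s$ is continuous, the first and the last set both have $\mathrm{d}a_s$-measure $w + \ell(s)$. Integrating over $s \in I$, we obtain \eqref{eq:crofton}.

Now let $\eta$ be a smooth $1$-form compactly supported in the interior of $D$, and let $h = f_{\sigma'} - f_\sigma$. By \eqref{eq:green} and \eqref{eq:crofton},
\begin{equation*}
\int_{\{s \in I\}} \int_{\gamma_\xi} \eta \dd\mu = \int_D h \dd\eta = \int_D \eta \wedge \mathrm{d}h = \int_D \eta(-J\nabla h) \dd A.
\end{equation*}
This is an equality of two finite vector measures in the interior of $D$, and \eqref{eq:flow} follows.
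\end{proof}

In transport language, the level lines of $\partial_s f_s$ are the rays along which a point mass at $s$ is carried to $\mathrm{d}a_s$, and $-f_s$ is the Kantorovich potential. Formula \eqref{eq:flow} identifies the resulting flow with a rotated gradient, as in \cite{DS,Gor,GRS}.

Denote by $SD$ the unit tangent bundle of $g$, and by $\theta$ the angle in its fibres with respect to a continuous positive orthonormal frame. Let $\Lambda$ be the measure $\mathrm{d}r \dd\mu(\xi)$ on the set $\{ (\xi,r) : 0 < r < \tau(\xi) \}$. We can now state the main result of this Section.

\begin{theorem}\label{thm:santalo}
Suppose that $g$ is continuous and $\tau$ satisfies \eqref{eq:H}. Then the map $(\xi,r) \mapsto \dot\gamma_\xi(r) \in SD$ sends $\Lambda$ to the Liouville measure $\mathrm{d}\theta \dd A$. In particular,
\begin{equation}\label{eq:area}
2\pi A(D) = \int_G \tau \dd\mu.
\end{equation}
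\end{theorem}

\begin{proof}
{\bf Step 1.} We show that at almost every point the vectors $\nabla f_s$ either go once around the unit circle without gaps, or all coincide. Let $Z_i = -J\nabla h_i$. Let $Y_i = Z_i/|Z_i|$ at the points of $D'$ where $Z_i \neq 0$, and $Y_i = 0$ elsewhere. By \eqref{eq:flow},
\begin{equation*}
\sum_i \int_D \nabla f_i \times \nabla h_i \dd A \leq \sum_i \int_D |Z_i| \dd A = \sum_i \int_{\{ s \in I_i \}} \langle Y_i, \dot\gamma_\xi \rangle \dd\Lambda \leq \int_G \tau \dd\mu.
\end{equation*}
By Proposition \ref{prop:stokes}, the leftmost term converges to the rightmost one, which is the total mass of $\Lambda$. Let $\alpha_i(x) \in (-\pi,\pi]$ be the oriented angle from $\nabla f_i$ to $\nabla f_{i+1}$. Then $|Z_i| = 2|\sin(\alpha_i/2)|$ and $\nabla f_i \times \nabla h_i = \sin\alpha_i$. We conclude that
\begin{gather}
\sum_i \int_D \big( 2|\sin(\alpha_i/2)| - \sin \alpha_i \big) \dd A \to 0, \label{eq:defect1} \\
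\sum_i \int_{\{ s \in I_i \}} \big( 1 - \langle Y_i, \dot\gamma_\xi \rangle \big) \dd\Lambda \to 0. \label{eq:defect2}
\end{gather}
On $[-\pi,\pi]$, the function $2|\sin(\alpha/2)| - \sin\alpha$ is positive for $\alpha \neq 0$, and it is at least $\frac{2}{\pi}|\alpha|$ for $\alpha < 0$. Hence, along a subsequence which we now fix, for a.e. $x$
\begin{equation}\label{eq:smallangles}
\max_i |\alpha_i| \to 0 \qquad \text{and} \qquad \sum_{\alpha_i < 0} |\alpha_i| \to 0.
\end{equation}
By Lemma \ref{lem:perimeter}, at such points $\limsup \sum_i |\alpha_i| \leq 2\pi$. The sum $\sum_i \alpha_i$ is a multiple of $2\pi$, so for large $n$ it equals $0$ or $2\pi$. If it equals $0$ for infinitely many $n$, then $\sum_i |\alpha_i| \to 0$ along these $n$, and $x$ belongs to
\begin{equation*}
E = \{ x \in D' : \ \nabla f_s(x) = \nabla f_0(x) \text{ for all } s \in Q \}.
\end{equation*}
Thus, for a.e. $x \notin E$ we have $\sum_i \alpha_i = 2\pi$ for all large $n$.

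{\bf Step 2.} We show that every point lies on a shortest path between boundary points. Consider
\begin{equation*}
\delta(x) = \min_{s,t \in \T} \big( f_s(x) + f_t(x) - \tau(s,t) \big).
\end{equation*}
This function is continuous, nonnegative and zero on $\partial D$. Suppose that $\{ \delta > 0 \}$ has a connected component $V$. No path $\gamma_\xi$ meets $V$, so each $\one_{\Omega_\xi}$ is constant on $V$. By \eqref{eq:crofton}, each $f_s - f_0$ is constant on $\overline{V}$, and then so is $\delta - 2f_0$. As $\delta = 0$ on $\partial V$, every $f_s$ is constant on $\partial V$. The set $\partial V$ has more than one point and $f_s$ vanishes only at $s$, so $\partial V$ is disjoint from $\partial D$.

Fix $x \in V$ and a point $y \in \partial V$ nearest to $x$. A shortest path from any $s \in \T$ to $x$ meets $\partial V$. Hence
\begin{equation*}
f_s(x) = f_s(y) + d(y,x) \qquad \text{for all } s \in \T.
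\end{equation*}
Since $\delta(y) = 0$, there are $s,t$ with $\tau(s,t) = f_s(y) + f_t(y)$. So $y$ lies between any two of the three points $s,t,x$, and it differs from each of them. For small $r$, take the points $z_1,z_2,z_3$ at distance $r$ from $y$ on shortest paths from $y$ to $s$, $t$ and $x$. Their mutual distances all equal $2r$. But in the Euclidean norm $g(y)$ we have
\begin{equation*}
\sum_{j<k} |z_j - z_k|^2 \leq 3 \sum_j |z_j - y|^2.
\end{equation*}
By \eqref{eq:blowup}, this gives $12 r^2 \leq (9+o(1)) r^2$, a contradiction. Hence $\delta \equiv 0$.

{\bf Step 3.} We show that $A(E) = 0$. Define $\delta_n$ like $\delta$, with $s$ and $t$ restricted to the points $s_i$. The functions $\delta_n$ are $2$-Lipschitz and converge uniformly to $\delta = 0$, so $\nabla \delta_n \to 0$ weakly* in $L^\infty$. On the other hand, $\delta_n$ is a minimum of finitely many functions whose gradients equal $2\nabla f_0$ on $E$. So $\nabla\delta_n = 2\nabla f_0$ a.e. on $E$, and
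\begin{equation*}
2A(E) = \int_E \langle \nabla\delta_n, \nabla f_0 \rangle \dd A \to 0.
\end{equation*}

{\bf Step 4.} Take $\varphi \in C(SD)$ and extend it to all tangent vectors by positive homogeneity of degree one. We have $|Y_i - \dot\gamma_\xi|^2 \leq 2(1 - \langle Y_i,\dot\gamma_\xi\rangle)$. Using \eqref{eq:defect2}, and then \eqref{eq:flow} for the fields $\varphi(Y_i)Y_i$, we get
\begin{equation*}
\int \varphi(\dot\gamma_\xi) \dd\Lambda = \lim_{n} \sum_i \int_{\{s \in I_i\}} \varphi(Y_i) \langle Y_i, \dot\gamma_\xi \rangle \dd\Lambda = \lim_n \int_D \sum_i \varphi(Z_i) \dd A.
\end{equation*}
If $\alpha_i > 0$, the vector $Z_i$ has length $2\sin(\alpha_i/2)$ and bisects the angle from $\nabla f_i$ to $\nabla f_{i+1}$. By Steps 1 and 3, at a.e. $x$ we have \eqref{eq:smallangles} and $\sum_i \alpha_i = 2\pi$ for large $n$. So $\sum_i \varphi(Z_i)$ differs by $o(1)$ from a Riemann sum, and it converges to $\int_0^{2\pi} \varphi(x,\theta) \dd\theta$. By Lemma \ref{lem:perimeter}, it is bounded by $2\pi\max_{SD}|\varphi|$. Dominated convergence completes the proof.
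\end{proof}

Next, we describe how the paths cross. A unit vector need not determine a path, so we disintegrate $\Lambda$. By Theorem \ref{thm:santalo},
\begin{equation*}
\Lambda = \int_{SD} \kappa_{x,\theta} \dd\theta \dd A(x),
\end{equation*}
where $\kappa_{x,\theta}$ is a probability measure carried by the pairs $(\xi,r)$ with $\dot\gamma_\xi(r) = (x,\theta)$. Define a measure on tuples $(x,\theta,\alpha,\xi,r,\xi',r')$, with $0 < \alpha < \pi$, by
\begin{equation}\label{eq:defnu}
\mathrm{d}\nu = \mathrm{d}\kappa_{x,\theta}(\xi,r) \dd\kappa_{x,\theta+\alpha}(\xi',r') \, \sin\alpha \dd\alpha \dd\theta \dd A(x).
\end{equation}
For $\nu$-a.e. tuple, $\gamma_\xi(r) = \gamma_{\xi'}(r') = x$ is an interior point at which the two paths are differentiable and make the oriented angle $\alpha$. The image of a measure under a map will be called the law of that map, although our measures are not normalised. Finally, for $\xi = (s,t)$ and $\xi' = (s',t')$, let
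\begin{equation*}
C = \{ (\xi,\xi') \in G \times G : \ s' \in \arc{s}{t}, \ t' \in \arc{t}{s} \}.
\end{equation*}

\begin{proposition}\label{prop:pairs}
Under $\nu$, the law of $(\xi,r,\alpha)$ is $\sin\alpha \dd\alpha \dd\Lambda$, and the law of $(\xi,\xi')$ is $(\mu \otimes \mu)|_C$.
\end{proposition}

\begin{proof}
The first claim is immediate from \eqref{eq:defnu}. For a bounded Borel function $\varphi$ on $G$, set
\begin{equation*}
\psi_\varphi(x) = \int_G \varphi(\xi) \one_{\Omega_\xi}(x) \dd\mu, \qquad b_\varphi(\sigma) = \int_G \varphi(\xi) \one_{\arc{t}{s}}(\sigma) \dd\mu,
\end{equation*}
\begin{equation*}
Z_\varphi(x) = \int_0^{2\pi} \Big( \int \varphi \dd\kappa_{x,\theta} \Big) e_\theta \dd\theta,
\end{equation*}
where $e_\theta$ is the unit vector at $x$ with angle $\theta$. Integrating \eqref{eq:green} against $\varphi\,\mu$, we get for every smooth $1$-form $\eta$
\begin{equation*}
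\int_D \psi_\varphi \dd\eta = \int_D \eta(Z_\varphi) \dd A + \int_{\partial D} b_\varphi \, \eta.
\end{equation*}
As $Z_\varphi$ is bounded, $\psi_\varphi$ belongs to $W^{1,\infty}$, its trace is $b_\varphi$, and
\begin{equation}\label{eq:gradpsi}
\nabla\psi_\varphi = JZ_\varphi.
\end{equation}
Let $\chi$ be another bounded Borel function on $G$. The Stokes formula gives
\begin{equation*}
\int_D Z_\varphi \times Z_\chi \dd A = \int_\T b_\varphi \dd b_\chi = \int_G \chi(\xi') \big( b_\varphi(t') - b_\varphi(s') \big) \dd\mu(\xi').
\end{equation*}
Let $m$ be the law of $(\xi,\xi')$ under $\nu$, and let $m_C = (\mu\otimes\mu)|_C$. The left-hand side is the integral of $\varphi(\xi)\chi(\xi') - \chi(\xi)\varphi(\xi')$ with respect to $m$. The right-hand side is the integral of the same function with respect to $m_C$. Hence $m - m^* = m_C - m_C^*$, where the star exchanges $\xi$ and $\xi'$. Since $m_C^*(C) = 0$, it follows that $m \geq m_C$. The mass of $m$ is $4\pi A(D)$. By \eqref{eq:mass} and \eqref{eq:area}, the mass of $m_C$ is $\int_G 2\tau \dd\mu = 4\pi A(D)$ as well. Therefore $m = m_C$.
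\end{proof}

Note that both laws in Proposition \ref{prop:pairs} depend only on $\tau$. This will allow us to compare two metrics with the same data.

\section{Applications to rigidity}\label{sec:rigidity}

We now turn to \eqref{eq:brp} and prove the main result of the paper.

\begin{theorem}\label{thm:rigidity}
Let $g_0$ be a continuous Riemannian metric on $D$ such that $(D,d_{g_0})$ is a $\mathrm{CAT}(0)$ space. Let $g$ be any continuous Riemannian metric on $D$ with $\tau_g = \tau_{g_0}$. Then there is an isometry of $(D,d_g)$ onto $(D,d_{g_0})$ which is the identity on $\partial D$.
\end{theorem}

We use the following standard properties of $\mathrm{CAT}(0)$ spaces (see \cite[Chapters II.1 and II.3]{BH}). Shortest paths are unique and depend continuously on their endpoints. Let $\widetilde\angle_p(y,z)$ be the angle at $p$ of the Euclidean triangle with the same side lengths as $p,y,z$. This comparison angle does not increase when $y$ or $z$ moves towards $p$ along the shortest path. Its limit as both points tend to $p$ is the Alexandrov angle. In particular, the Alexandrov angles of a triangle are at most its comparison angles, and their sum is at most $\pi$. By \eqref{eq:blowup}, if two shortest paths are differentiable at $p$, their Alexandrov angle is the $g_0$-angle between their velocities.

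\begin{lemma}\label{lem:cat}
Let $g_0$ be as in Theorem \ref{thm:rigidity}. Then: \\
(1) Any two points of $D$ lie on a shortest path between two boundary points; \\
(2) $\tau_{g_0}$ satisfies \eqref{eq:H}.
\end{lemma}

\begin{proof}
In this proof, $d = d_{g_0}$ and $\tau = \tau_{g_0}$.

(1) Let $p \neq q$. Among the shortest paths which start at $p$ and contain $q$, choose a longest one, and call its endpoint $z$. No shortest path from $p$ to another point passes through $z$, so $D \setminus \{z\}$ contracts to $p$ along shortest paths. Hence $z \in \partial D$. Now extend the path from $z$ beyond $p$ in the same way.

(2) For a.e. $s$, the derivative $\partial_s\tau(s,t)$ exists for all $t \in Q$. Fix such an $s$ and a number $M \geq 2$. For $s'$ close to $s$, put $\varepsilon = d(s,s')$ and $u(y) = d(s',y) - d(s,y)$. For $t \neq s$, let $y_t$ be the point at distance $M\varepsilon$ from $s$ on the shortest path to $t$, and let $\beta_t = \widetilde\angle_s(s',y_t)$. Then
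\begin{equation*}
-\varepsilon\cos\beta_t \leq -\varepsilon \cos \widetilde\angle_s(s',t) \leq u(t) \leq u(y_t) \leq -\varepsilon\cos\beta_t + \varepsilon/M.
\end{equation*}
The first inequality is the monotonicity of comparison angles, the third is the triangle inequality, and the other two follow from the law of cosines.

By \eqref{eq:blowup}, as $s' \to s$ the comparison angles at $s$ between the points $s',y_t,y_{t'}$ differ by $o(1)$ from the corresponding angles in the Euclidean norm $g_0(s)$. Hence
\begin{equation*}
|\beta_t - \beta_{t'}| \leq \widetilde\angle_s(y_t,y_{t'}) + o(1) \leq \widetilde\angle_s(t,t') + o(1).
\end{equation*}
Letting $s' \to s$ and then $M \to \infty$, we obtain
\begin{equation*}
\limsup_{s' \to s} \bigg| \frac{\tau(s',t) - \tau(s,t)}{s'-s} - \frac{\tau(s',t') - \tau(s,t')}{s'-s} \bigg| \leq \ell(s) \, \widetilde\angle_s(t,t').
\end{equation*}
The right-hand side tends to $0$ as $t' \to t$. Since $Q$ is dense, $\partial_s\tau(s,t)$ exists for every $t \neq s$ and is continuous in $t$.
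\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
By Lemma \ref{lem:cat}, the results of Section \ref{sec:formulas} apply to both metrics, with the same $\tau$, $\mu$ and $\Lambda$. Objects attached to $g_0$ carry the index $0$. We will show that almost every pair of paths crosses at the same angle, and at the same place, in the two metrics.

{\bf Step 1.} Call $(\xi,\xi') \in C$ \emph{transversal} if $\gamma^0_\xi$ and $\gamma^0_{\xi'}$ have a common interior point of $D$ at which both are differentiable and make an oriented angle $\Theta(\xi,\xi') \in (0,\pi)$. By uniqueness of shortest paths, this is then their only common point. We write it as $\gamma^0_\xi(R(\xi,\xi'))$.

By Proposition \ref{prop:pairs} for $g_0$, almost every pair with respect to $(\mu\otimes\mu)|_C$ is transversal, and under this measure the law of $(\xi,R,\Theta)$ is $\sin\alpha\dd\alpha\dd\Lambda$. Now apply the same Proposition to $g$. It follows that $(\xi,\xi')$ is transversal $\nu$-a.e., and
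\begin{equation}\label{eq:samelaw}
(\xi,R,\Theta) \text{ and } (\xi,r,\alpha) \text{ have the same law } \sin\alpha\dd\alpha\dd\Lambda \text{ under } \nu.
\end{equation}
We also record a consequence of \eqref{eq:separation} for transversal pairs. The path $\gamma^0_{\xi'}$ is outside $\Omega^0_\xi$ before the common point and inside after it. The path $\gamma^0_\xi$ is inside $\Omega^0_{\xi'}$ before the common point and outside after it.

{\bf Step 2.} We claim that if $(\xi,\xi')$, $(\xi',\xi'')$ and $(\xi,\xi'')$ are transversal, then
\begin{equation}\label{eq:superadditive}
\Theta(\xi,\xi') + \Theta(\xi',\xi'') \leq \Theta(\xi,\xi'').
\end{equation}
Let $p$, $q$ and $o$ be the common points of these three pairs, in this order. If two of them coincide, then all three do, and \eqref{eq:superadditive} is an equality. Assume that they are distinct.

Suppose that $o$ comes after $p$ on $\gamma^0_\xi$. Then $o \notin \Omega^0_{\xi'}$, so $o$ comes before $q$ on $\gamma^0_{\xi''}$. Hence $q \in \Omega^0_\xi$, and so $q$ comes after $p$ on $\gamma^0_{\xi'}$. If instead $o$ comes before $p$, the same reasoning reverses all three orders. In both cases, the angles of the triangle $p,q,o$ are $\Theta(\xi,\xi')$, $\Theta(\xi',\xi'')$ and $\pi - \Theta(\xi,\xi'')$. Their sum is at most $\pi$, which is \eqref{eq:superadditive}.

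{\bf Step 3.} We prove that $\Theta = \alpha$ holds $\nu$-a.e. Consider triples of $g$-paths through a point, with the measure
\begin{equation}\label{eq:triples}
\mathrm{d}\kappa_{x,\theta}(\xi,r) \dd\kappa_{x,\theta+\alpha}(\xi',r') \dd\kappa_{x,\theta+\alpha+\beta}(\xi'',r'') \dd\alpha\dd\beta\dd\theta\dd A(x),
\end{equation}
where $\alpha,\beta > 0$ and $\alpha+\beta < \pi$. The law of the first two paths, together with their directions, is $\frac{\pi-\alpha}{\sin\alpha}\,\nu$, and so is the law of the last two. The law of the first and the third is $\frac{\alpha}{\sin\alpha}\,\nu$. In particular, \eqref{eq:superadditive} holds for almost every triple. We subtract $\alpha+\beta$ from both sides and integrate, which gives
\begin{equation}\label{eq:correlation}
\int k(\alpha) (\Theta - \alpha) \dd\nu \geq 0, \qquad \text{where } k(\alpha) = \frac{3\alpha - 2\pi}{\sin\alpha}.
\end{equation}
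The function $k$ is strictly increasing on $(0,\pi)$. Indeed, $k'(\alpha)\sin^2\alpha = 3\sin\alpha + (2\pi - 3\alpha)\cos\alpha$. The second term is negative only for $\frac{\pi}{2} < \alpha < \frac{2\pi}{3}$, where it is larger than $-1$ while the first term is larger than $2$.

Let $K$ be a primitive of $k$. It is strictly convex and has logarithmic singularities at $0$ and $\pi$. By \eqref{eq:samelaw}, the functions $K(\Theta)$ and $K(\alpha)$ have the same finite integral with respect to $\nu$. So \eqref{eq:correlation} yields
\begin{equation*}
\int \big( K(\Theta) - K(\alpha) - k(\alpha)(\Theta-\alpha) \big) \dd\nu \leq 0.
\end{equation*}
The integrand is positive unless $\Theta = \alpha$, and the claim follows.

{\bf Step 4.} We prove that $R = r$ holds $\nu$-a.e. Condition $\nu$ on $(\xi,\alpha)$. By \eqref{eq:samelaw} and Step 3, both $r$ and $R$ are then uniformly distributed on $(0,\tau(\xi))$. Take two typical samples $(r_1,\xi_1)$ and $(r_2,\xi_2)$ of $(r,\xi')$, and write $\xi = (s,t)$, $\xi_j = (s_j,t_j)$ and $R_j = R(\xi,\xi_j)$. It suffices to show that
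\begin{equation}\label{eq:monotone}
R_1 < R_2 \quad \Longrightarrow \quad r_1 \leq r_2.
\end{equation}
Indeed, for every $c$ the events $\{R < c < r\}$ and $\{ r < c < R\}$ have equal conditional probability, and by \eqref{eq:monotone} they cannot both have positive probability.

Suppose that $R_1 < R_2$. First, the paths $\gamma^0_{\xi_1}$ and $\gamma^0_{\xi_2}$ are disjoint. By Step 1, a common point $z$ would come after the crossing with $\gamma^0_\xi$ on both paths, or before it on both. The triangle $\gamma^0_\xi(R_1), \gamma^0_\xi(R_2), z$ would then have two angles equal to $\alpha$ and $\pi-\alpha$. Its comparison angles are not smaller and add up to $\pi$, so they would be $\alpha$, $\pi-\alpha$ and $0$. No Euclidean triangle with distinct vertices has these angles, even a degenerate one.

It follows that the connected sets $\gamma^0_\xi([0,R_1]) \cup \gamma^0_{\xi_1}$ and $\gamma^0_\xi([R_2,\tau(\xi)]) \cup \gamma^0_{\xi_2}$ are disjoint. By the crossing principle, the cyclic order of the endpoints is $s,s_1,s_2,t,t_2,t_1$. So the $g_0$-shortest paths from $s_1$ to $t_2$ and from $s_2$ to $t_1$ have a common point. This point cannot lie on both $\gamma^0_{\xi_1}$ and $\gamma^0_{\xi_2}$, and hence
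\begin{equation}\label{eq:strict}
\tau(s_1,t_2) + \tau(s_2,t_1) > \tau(s_1,t_1) + \tau(s_2,t_2).
\end{equation}

We now pass to the metric $g$. By \eqref{eq:strict} and the triangle inequality, the sets
\begin{equation*}
B_j = \{ z \in D : \ f_{s_j}(z) + f_{t_j}(z) = \tau(\xi_j) \}, \qquad j = 1,2,
\end{equation*}
are disjoint. The set $B_j$ contains $\gamma_{\xi_j}$, which passes through $\gamma_\xi(r_j)$. The set $\gamma_\xi([0,r_2]) \cup \gamma_{\xi_2}$ joins $s$ to $s_2$, so it meets $\gamma_{\xi_1}$. Hence $\gamma_\xi([0,r_2])$ meets $\gamma_{\xi_1}$. If $r_1 > r_2$, then $\gamma_\xi(r_2)$ lies on a shortest path between two points of $\gamma_{\xi_1}$, and therefore belongs to $B_1$. It also belongs to $B_2$, a contradiction. This proves \eqref{eq:monotone}.

{\bf Step 5.} By Step 4, for almost every triple in \eqref{eq:triples} the point $\gamma^0_\xi(r)$ lies on $\gamma^0_{\xi'}$ and on $\gamma^0_{\xi''}$. The same holds for the point $\gamma^0_{\xi'}(r')$. These two paths meet only once, so $\gamma^0_\xi(r) = \gamma^0_{\xi'}(r')$ holds $\nu$-a.e. Thus $r$ and $r'$ are the same functions of $(\xi,\xi')$ under $\nu$ as under $\nu_0$. By Proposition \ref{prop:pairs},
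\begin{equation}\label{eq:samelaw2}
(\xi,r,\xi',r') \text{ has the same law under } \nu \text{ and under } \nu_0.
\end{equation}
Fix an arc $[\sigma,\sigma']$, and let $\varphi$ be the indicator function of $\{ s \in [\sigma,\sigma'] \} \subset G$. By \eqref{eq:crofton} and \eqref{eq:gradpsi}, the function $h = f_{\sigma'} - f_\sigma$ satisfies $\nabla h = JZ_\varphi$ a.e. By Theorem \ref{thm:santalo}, we get $(h\circ\gamma_\xi)'(r) = Z_\varphi \times \dot\gamma_\xi(r)$ for $\Lambda$-a.e. $(\xi,r)$. Hence, for every bounded Borel function $\chi(\xi,r)$,
\begin{equation*}
\int \chi(\xi,r) \, (h\circ\gamma_\xi)'(r) \dd\Lambda = \int \big( \chi(\xi',r')\varphi(\xi) - \chi(\xi,r)\varphi(\xi') \big) \dd\nu.
\end{equation*}
The same formula holds for $g_0$, and by \eqref{eq:samelaw2} the right-hand sides agree. So for $\mu$-a.e. $\xi$ the Lipschitz functions $h\circ\gamma_\xi$ and $h^0\circ\gamma^0_\xi$ have the same derivative. They also agree at $r=0$, and so they coincide. We apply this to all $\sigma,\sigma' \in Q$, extend by continuity to all $\sigma,\sigma'$, and take $\sigma = s$. This shows that for $\mu$-a.e. $\xi$
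\begin{equation}\label{eq:samedistances}
f_{\sigma'}(\gamma_\xi(r)) = f^0_{\sigma'}(\gamma^0_\xi(r)) \qquad \text{for all } r \text{ and all } \sigma' \in \T.
\end{equation}

{\bf Step 6.} Define $F, F_0 : D \to C(\T)$ by $F(x)(s) = f_s(x)$ and $F_0(x)(s) = f^0_s(x)$. The map $F$ is $1$-Lipschitz for $d_g$. By Lemma \ref{lem:cat}(1), $F_0$ is an isometric embedding for $d_{g_0}$. By Theorem \ref{thm:santalo}, the points $\gamma_\xi(r)$ in \eqref{eq:samedistances} are dense in $D$, so $F(D) \subset F_0(D)$. Therefore
\begin{equation*}
\Phi = F_0^{-1} \circ F : (D,d_g) \to (D,d_{g_0})
\end{equation*}
is well defined, $1$-Lipschitz, and equal to the identity on $\partial D$. It preserves distances to boundary points. Since $g_0$-shortest paths are unique, $\Phi(\gamma_\xi(r)) = \gamma^0_\xi(r)$ for all $\xi$ and $r$. In particular, $\Phi$ is onto.

The Jacobian of $\Phi$ with respect to $A$ and $A_0$ is at most $1$, and $A(D) = A_0(D)$ by \eqref{eq:area}. By the area formula, the Jacobian equals $1$ a.e. and the set $W$ of points with exactly one preimage has full measure. Then $\Phi^{-1}(W)$ has full measure too.

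Take $x,x' \in \Phi^{-1}(W)$. By Lemma \ref{lem:cat}(1), we have $\Phi(x) = \gamma^0_\xi(r)$ and $\Phi(x') = \gamma^0_\xi(r')$ for some $\xi$, $r$ and $r'$. The preimages are unique, so $x = \gamma_\xi(r)$ and $x' = \gamma_\xi(r')$. Hence
\begin{equation*}
d_g(x,x') = |r-r'| = d_{g_0}(\Phi(x),\Phi(x')).
\end{equation*}
By density, $\Phi$ is an isometry.
\end{proof}

Theorem \ref{thm:rigidity} applies to every smooth metric $g_0$ on $D$ with nonpositive Gauss curvature, whatever the shape of the boundary. Such a surface is locally $\mathrm{CAT}(0)$ by \cite{ABB}, hence $\mathrm{CAT}(0)$ by the Cartan--Hadamard theorem \cite[Theorem II.4.1]{BH}. The next Example shows that it also covers very rough metrics.

\begin{example}
Let $(z_j)_{j \geq 1}$ be a dense sequence in $B(0,\frac12) \subset \mathbb{C}$, and set
\begin{equation*}
u(z) = \sum_{j \geq 1} 8^{-j} \max\big( \log|z-z_j|, -4^j \big), \qquad g_0 = e^{2u}|\mathrm{d}z|^2.
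\end{equation*}
The function $u$ is continuous and subharmonic, and it is harmonic near $\partial D$. Hence $g_0$ is locally $\mathrm{CAT}(0)$, in the interior by \cite{Res} and near the boundary by \cite{ABB}, and Theorem \ref{thm:rigidity} applies. The mean of $u$ over the circle with centre $z_j$ and radius $\exp(-4^j/2)$ exceeds $u(z_j)$ by at least $2^{-j-1}$. So $g_0$ is not H\"older continuous in any open subset of $B(0,\frac12)$.
\end{example}

The sign of the curvature is essential in Steps 2 and 4. We do not prove that every smooth simple metric is boundary rigid among continuous metrics. For such metrics, we obtain only that the area is determined, by \eqref{eq:area}, and the conformal result of the next Section.

\section{Stability}\label{sec:stability}

In this last Section we treat \eqref{eq:ikp}. For smooth simple metrics, the estimate \eqref{eq:lipschitzstability} below is due to Mukhometov \cite{Muk}. Here the only hypothesis besides continuity concerns the data, and the constants involve no a priori bounds on the conformal factors.

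\begin{theorem}\label{thm:stability}
Let $g$ be a continuous Riemannian metric on $D$ with area measure $A$, and let $\rho_1,\rho_2$ be positive continuous functions on $D$. Let $\tau_j$ be the boundary distance function of $g_j = \rho_j^2 g$, and let $L_j$ be the $g_j$-length of $\partial D$. Suppose that $\tau_1$ and $\tau_2$ satisfy \eqref{eq:H}. Then
\begin{align}
\int_D (\rho_1-\rho_2)^2 \dd A &\leq \frac{1}{2\pi} \int_\T\int_\T |\partial_s(\tau_1-\tau_2)|^2 \dd s\dd t, \label{eq:lipschitzstability} \\
\int_D (\rho_1-\rho_2)^2 \dd A &\leq \frac{L_1+L_2}{\pi} \, \|\tau_1-\tau_2\|_\infty. \label{eq:holderstability}
\end{align}
In particular, a positive continuous conformal factor whose data satisfy \eqref{eq:H} is determined by these data among all positive continuous conformal factors.
\end{theorem}

\begin{proof}
Measured in the metric $g$, we have $|\mathrm{d}f^1_i| = \rho_1$ a.e. By Lemma \ref{lem:perimeter} applied to $g_2$, we also have $\sum_i |\mathrm{d}h^2_i| \leq 2\pi\rho_2$ a.e. Proposition \ref{prop:stokes} then gives
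\begin{equation*}
\int_G \tau_1 \dd\mu_2 \leq 2\pi \int_D \rho_1\rho_2 \dd A,
\end{equation*}
and the same holds with the indices exchanged. By \eqref{eq:area}, $\int_G \tau_j \dd\mu_j = 2\pi\int_D \rho_j^2 \dd A$. Setting $u = \tau_1-\tau_2$, we obtain
\begin{equation}\label{eq:mukhometov}
2\pi\int_D (\rho_1-\rho_2)^2 \dd A \leq \int_G u \dd(\mu_1-\mu_2).
\end{equation}
Since $\mu_j(G) = 2L_j$, this implies \eqref{eq:holderstability}.

For a.e. $s$, the function $\partial_s u(s,\cdot)$ has bounded variation on $(s,s+2\pi)$, while $u(s,\cdot)$ is Lipschitz and vanishes at both ends. Integrating by parts in $t$, we see that the right-hand side of \eqref{eq:mukhometov} equals $-\iint \partial_s u \, \partial_t u \dd s\dd t$. As $u$ is symmetric, $\partial_s u$ and $\partial_t u$ have the same $L^2$ norm, and \eqref{eq:lipschitzstability} follows from the Cauchy--Schwarz inequality.

For the last claim, note that if $\tau_1$ satisfies \eqref{eq:H} and $\tau_2 = \tau_1$, then $\tau_2$ satisfies \eqref{eq:H} too.
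\end{proof}

We close with three Examples, which show that the constant in \eqref{eq:lipschitzstability} is optimal and that neither hypothesis can be removed. In all of them, $g$ is the Euclidean metric.

\begin{example}
Let $\rho_1,\rho_2$ be constants. Then $\tau_j(s,t) = 2\rho_j|\sin\frac{t-s}{2}|$, and both sides of \eqref{eq:lipschitzstability} equal $\pi(\rho_1-\rho_2)^2$.
\end{example}

\begin{example}
Let $\rho$ be smooth and positive, with $\rho = 1$ on $\partial D$ and $\rho \geq 10$ for $\frac14 \leq |x| \leq \frac12$. A path between boundary points which enters $B(0,\frac14)$ has length at least $5$, whereas $\tau \leq \pi$. So $\rho$ may be changed inside $B(0,\frac14)$ without changing $\tau$. Hence uniqueness fails without \eqref{eq:H}, even for smooth factors.
\end{example}

\begin{example}
Let $U \subset D$ be a relatively open set of area less than $1$ which contains all chords with endpoints in $Q$. Let $\rho = 1$ on $U$ and $\rho = 2$ elsewhere. This function is upper semicontinuous. Its travel times are Lipschitz and agree with the Euclidean ones on $Q \times Q$, hence everywhere. Nevertheless, $\rho \neq 1$ on a set of positive measure.
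\end{example}

\end{document}
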